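# Rational maps with the same non-smooth Julia set have the same measure of maximal entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two rational maps with the same Julia set have the same measure of maximal entropy, unless this set is the sphere, a circle or a circular arc. No assumption is made on critical orbits or Fatou components. We also prove that every local holomorphic isomorphism between non-smooth Julia sets is algebraic, provided one of the two maps has an attracting or parabolic cycle.

## 1. Introduction

Rational maps have degree at least 2 unless stated otherwise, and juxtaposition denotes composition. We write $J_f$ for the Julia set and $\mu_f$ for the measure of maximal entropy. This is the unique non-atomic probability measure with $f^*\mu_f\propto\mu_f$, where $\propto$ means equality up to a positive constant. A Julia set is *smooth* if it is $\hat{\mathbb C}$, a circle or an arc of a circle.

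### Previous results

Polynomials with the same Julia set are classified [BE, Be, SS]. For rational maps with non-smooth Julia sets, results of Levin [Le] and Levin–Przytycki [LP], in the form given by Ye [Ye], show that $\mu_f=\mu_g$ if and only if some iterates $F$ of $f$ and $G$ of $g$ satisfy
$$FG=FF,\qquad GF=GG. \tag{1}$$
From $J_f=J_g$ alone, an algebraic relation between $f$ and $g$ was known under each of the following hypotheses.

* There are no parabolic basins, Siegel disks or Herman rings (Levin–Przytycki [LP]).
* Some tangent cone of $J_f$ is a finite union of half-lines, and every critical point of $f$ in $J_f$ lands on a repelling cycle (Dinh [Di], who obtains $f^{m_1}g\cdots f^{m_k}g=f^m$).
* The non-conical points of one of the maps have Hausdorff dimension zero (Ji–Xie [JX]).

The general problem is recorded as open by Dujardin [Du] in October 2026.

Dujardin, Favre and Gauthier [DFG] asked whether every *local* isomorphism between non-smooth Julia sets is algebraic. After work in [Lu] and [DFG], Ji and Xie [JX] proved this in three cases: under the dimension hypothesis above; when the isomorphism matches the classes of suitable invariant measures; and for two polynomials, one of whose Julia sets is disconnected or locally connected.

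### New results

**Theorem A.** *Let $J_f$ be non-smooth, and let $g$ be a rational map of degree $\ge1$ with $g^{-1}(J_f)=J_f$. Then $g^*\mu_f=(\deg g)\mu_f$. In particular, if $\deg g\geq2$, then $\mu_g=\mu_f$.*

Together with the criterion (1), this gives the following.

**Corollary.** *If $J_f$ is non-smooth, the following are equivalent: (i) $g^{-1}(J_f)=J_f$; (ii) $J_g=J_f$; (iii) $\mu_g=\mu_f$; (iv) some iterates of $f$ and $g$ satisfy (1).*

Thus Dinh's equation holds for every non-smooth common Julia set, in the sharper form $f^ag^b=f^{2a}$.

Theorem A fails for every $f$ with smooth Julia set. Indeed, such a set is preserved by a hyperbolic Möbius map $A$, and $A$ preserves no non-atomic probability measure. So $AfA^{-1}$ has the same Julia set as $f$ but a different measure.

Call a non-constant holomorphic map $\sigma:U\to\hat{\mathbb C}$ on a domain $U$ *$(g,f)$-algebraic* if its graph lies in an irreducible algebraic curve that is preperiodic under $g^a\times f^b$ for some $a,b\ge1$.

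**Theorem B.** *Let $J_f$ and $J_g$ be non-smooth, and suppose that $f$ or $g$ has an attracting (possibly superattracting) or parabolic cycle. Let $\sigma:U\to\hat{\mathbb C}$ be holomorphic on a domain $U$, with $\sigma^{-1}(J_f)=U\cap J_g\ne\emptyset$. Then $\sigma$ is $(g,f)$-algebraic, and $\sigma^*\mu_f\propto\mu_g$ on $U$.*

Theorem B applies whenever one of the maps is a polynomial. We leave the local question open when all periodic Fatou components of both maps are rotation domains. Theorem A has no such restriction.

### Method

As in [LP] and [JX], we apply Levin's finiteness theorem to rescaled maps. Earlier arguments obtain normal families with non-constant limits from distortion or measure estimates. We use only that a shrinking disk returns to a definite size in *linear time* (Lemma 3), which can be checked inside the Fatou set. Parabolic basins need an additional length–area argument, and rotation domains are treated in Sections 6 and 7.

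## 2. Tools

Distances and areas are spherical unless stated otherwise. A *basin* of $f$ is an invariant Fatou component of attracting, superattracting or parabolic type. We freely use Sullivan's theorem, the finiteness and classification of periodic Fatou components, and Fatou coordinates [Mi]. We also use three further results.

**(L)** (Levin [Le, Theorem 1]; see [DFG, Theorem 2.1].) *Let $J$ be a non-smooth Julia set. Let $h_n:D\to\hat{\mathbb C}$ be holomorphic maps on a domain, with $h_n^{-1}(J)$ non-empty and independent of $n$. If $h_n$ converges locally uniformly to a non-constant map $H$, then $h_n=H$ for all large $n$.*

The cited statement assumes $h_n^{-1}(J)=D\cap J$. Precomposing with a local inverse of one of the $h_n$ reduces to that case.

**(F)** ([DFG, Corollary 2.4].) *Let $J_g$ be non-smooth, and let $D$ be a domain meeting $J_g$. Only finitely many holomorphic maps $\phi:D\to\hat{\mathbb C}$ satisfy $\phi^{-1}(J_g)=D\cap J_g$ and $\phi^*\mu_g=c\,\mu_g|_D$ with $1\le c\le\deg g$.*

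**(I)** (Ji–Xie [JX, Theorem 2.1], extending Inou [In].) *Let $f,g$ be non-Lattès. Let $D$ be a domain and $D'\subset D$ an open set such that $g:D'\to D$ is non-injective and has a repelling fixed point. If $H:D\to\hat{\mathbb C}$ is non-constant and holomorphic, and $Hg=fH$ on $D'$, then the graph of $H$ lies in an irreducible algebraic curve invariant under $g\times f$.*

Being $(g,f)$-algebraic is unaffected by restricting $\sigma$ or by passing to iterates of $f$ and $g$. An injective $\sigma$ is $(g,f)$-algebraic exactly when $\sigma^{-1}$ is $(f,g)$-algebraic.

**Lemma 1.** *Let $J_g\neq\hat{\mathbb C}$, and let $\sigma$ be non-constant and holomorphic on a domain $U$.*

1. *If $\eta$ is a local inverse branch of $g^n$ with values in $U$, and $f^m\sigma\eta$ is $(g,f)$-algebraic, then so is $\sigma$.*
2. *If $\sigma$ is $(g,f)$-algebraic, then $\sigma^*\mu_f\propto\mu_g$ on $U$.*

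*Proof.* (1) Let $Z$ be the $(g^a\times f^b)$-preperiodic curve for $f^m\sigma\eta$. The graph of $\sigma$ lies in an irreducible component $Z'$ of $(g^n\times f^m)^{-1}Z$. For large $k$, the curve $(g^a\times f^b)^kZ'=(g^{ka-n}\times f^{kb-m})Z$ is preperiodic, since these product maps commute.

(2) Replacing $(a,b)$ by a multiple, we may assume that $z\mapsto(g^az,f^b\sigma z)$ takes values in an irreducible invariant curve. On its normalization, $g^a\times f^b$ induces a map $G$ of degree at least 2. The normalization is a sphere, because $g$ is not Lattès. The pullbacks of $\mu_g$ and $\mu_f$ by the two projections are non-atomic measures $\nu$ with $G^*\nu\propto\nu$, so they are proportional. Pull this relation back to $U$. ∎

**Lemma 2.** *Let $K$ be a compact subset of a domain $V$. There is $C=C(K,V)$ such that any injective holomorphic maps $\phi_1,\dots,\phi_M:V\to\hat{\mathbb C}$ with disjoint images satisfy $\sum_j(\operatorname{diam}\phi_jK)^2\le C$. In particular, the mean of these diameters is at most $\sqrt{C/M}$.*

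*Proof.* Let $B'\Subset B\subset V$ be concentric disks. By Cauchy–Schwarz, some intermediate circle has $\phi_j$-image of length $O(\operatorname{area}(\phi_jB)^{1/2})$. When this area is small, $\phi_jB'$ lies on the small side of that Jordan curve. Hence $(\operatorname{diam}\phi_jB')^2=O(\operatorname{area}\phi_jV)$ in all cases. Cover $K$ by a connected finite union of such disks $B'$, and sum over $j$. ∎

## 3. Linear return time forces exact relations

**Lemma 3.** *Let $J$ be a non-smooth Julia set, and let $\mathcal A$ be a finite set of rational maps $a$ with $a^{-1}(J)=J$. Let $D'$ be a compact subset of a domain $D$. Let $h_n:D\to\hat{\mathbb C}$ be holomorphic maps such that $h_n^{-1}(J)$ is non-empty and independent of $n$, and*
$$h_{n+1}(D)\subset h_n(D'),\qquad \operatorname{diam}h_n(D)\to0 .$$
*Suppose there are a compact set $K$ disjoint from $J$ and a constant $C$ such that, for infinitely many $n$, some composition of at most $Cn$ elements of $\mathcal A$ sends a point of $h_n(D)$ into $K$.*

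*Then there is a non-constant map $H$ such that $s_nh_n=H$ for infinitely many $n$, where the $s_n$ are compositions of elements of $\mathcal A$ whose lengths tend to infinity.*

*Proof.* Fix a small $\varepsilon>0$ with $\varepsilon<\operatorname{dist}(K,J)$. Let $L>1$ be a Lipschitz constant for all elements of $\mathcal A$. Let $T(n)$ be the least length of a composition $s$ with $\operatorname{diam}sh_n(D)\ge\varepsilon$.

The function $T$ is non-decreasing and tends to infinity. Every set $sh_n(D)$ meets $J$, so $T(n)\le Cn$ infinitely often. Therefore $T(n+1)-T(n)\le C+1$ for infinitely many $n$.

For large such $n$, take a composition realizing $T(n+1)$, and let $s_n$ consist of the first $T(n)-1$ maps applied. Then
$$\operatorname{diam}s_nh_n(D)<\varepsilon,\qquad \operatorname{diam}s_nh_n(D')\ge\varepsilon L^{-C-2}.$$
By the first inequality, the maps $s_nh_n$ form a normal family. By the second, its limits are non-constant. Apply (L) to a convergent subsequence. ∎

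## 4. Horseshoes accessible from a basin

Words are taken in the alphabet $\{0,1\}$, and $\omega|n$ is the prefix of length $n$ of an infinite word $\omega$. Random words have independent, uniformly distributed letters.

A *horseshoe* for $g$ consists of:

* a disk $D$ and two inverse branches $\gamma_0,\gamma_1$ of an iterate $g^N$ on $D$, whose images have disjoint closures contained in $D$;
* a point $z_*\in D$ and paths $\ell_i\subset D$ from $z_*$ to $\gamma_i(z_*)$.

Put $\ell=\ell_0\cup\ell_1$, $\gamma_w=\gamma_{w_1}\cdots\gamma_{w_n}$ and $D_w=\gamma_wD$. Then $\operatorname{diam}D_w\to0$ as $|w|\to\infty$. Let $\beta_\omega$ be the concatenation of the paths $\gamma_{\omega|n}(\ell_{\omega_{n+1}})$, $n\ge0$, together with its limiting endpoint.

The next proof uses geometric coding trees, as in Przytycki–Zdunik [PZ], and the classical count of inverse branches [Ly].

**Lemma 4.** *Let $\Omega$ be a basin of $g$, and let $U$ be an open set meeting $J_g$. There is a horseshoe for $g$ with $\ell\subset\Omega$, together with an inverse branch $\eta:D\to U$ of an iterate of $g$.*

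*Proof.* **The tree.** Let $P$ be the set of critical values of all iterates of $g$. The set $\overline P\cap\Omega$ is countable, so $\Omega\setminus\overline P$ is connected. Choose $x_\emptyset\in\Omega\setminus\overline P$. Since $g:\Omega\to\Omega$ has degree at least 2, this point has distinct preimages $x_0,x_1\in\Omega\setminus\overline P$. Join it to them by paths $\alpha_0,\alpha_1$ in $\Omega\setminus\overline P$.

Inductively, let $\alpha_{wi}$ be the lift of $\alpha_i$ under $g^{|w|}$ starting at $x_w$, and let $x_{wi}$ be its endpoint. All these paths lie in $\Omega$. We have $g(x_{iw})=x_w$, and distinct words of equal length give distinct points.

Cover $\alpha_0\cup\alpha_1$ by finitely many disks avoiding $\overline P$. Lemma 2, applied to the inverse branches on these disks, gives
$$\sum_{|w|=n}(\operatorname{diam}\alpha_w)^2\le C. \tag{2}$$
So for almost every $\omega$ we have $\sum_n\operatorname{diam}\alpha_{\omega|n}<\infty$, and the branch $\alpha_{\omega|1},\alpha_{\omega|2},\dots$ converges to a point $\pi(\omega)$. Since $g\pi(i\omega)=\pi(\omega)$, the distribution $\nu$ of $\pi$ is $g$-invariant and mixing.

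The measure $\nu$ has no atom. Otherwise, by mixing, it is a Dirac mass at a fixed point $q$. For typical $\omega$, the distinct points $x_{0(\omega|n)}$ and $x_{1(\omega|n)}$ tend to $q$ and have the same image. So $q$ is superattracting. Then $x_\emptyset=g^n(x_{\omega|n})\to q\in P$, a contradiction.

**Choice of the disk.** Pick $x\in\operatorname{supp}\nu\setminus P$. Let $c$ be the number of critical values of $g$, and choose $l$ with $\sum_{k\ge l}c2^{-k}\le1/4$. Let $r>0$ be so small that $B(x,4r)$ contains no critical value of $g^l$.

With positive probability, a random branch eventually stays in $B(x,r)$. By martingale convergence, there is a word $u$ such that, conditionally on $\omega$ beginning with $u$, the branch from $x_u$ onward lies in $B(x,r)$ with probability at least $3/4$.

Call $w$ *regular* if $g^{|w|}$ has an inverse branch on $B(x,4r)$ sending $x_u$ to $x_{wu}$. Words of length at most $l$ are regular. Call a regular word *critical* if the image of its branch contains a critical value of $g$. The images are disjoint, so there are at most $c$ critical words of each length. Every irregular word has a critical proper suffix of length at least $l$. Hence $uv$ is irregular for at most $2^n/4+c|u|$ words $v$ of length $n$.

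By (2) and Lemma 2, at least $2^n/2-O(1)$ words $v$ of length $n$ therefore satisfy all of the following:

* the tree path from $x_u$ to $x_{uv}$ lies in $B(x,r)$;
* the $|u|$ edges from $x_{uv}$ to $x_{uvu}$ have total diameter less than $r$;
* $uv$ is regular, and its branch maps $\overline{B(x,3r)}$ to a set of diameter less than $r$.

Two such words give a horseshoe with $D=B(x,3r)$ and $z_*=x_u$.

A horseshoe contains a repelling periodic point, and $r$ can be arbitrarily small. So $x\in J_g$, and $x$ has an iterated preimage in $U$. As $x\notin P$, the branch $\eta$ exists for small $r$. ∎

## 5. The main proposition

In the next statement, $J$ is not assumed to equal $J_f$. This is needed in Section 6.

**Proposition 5.** *Let $J$ be a non-smooth Julia set, let $f^{-1}(J)=J$, and let $\Omega$ be a basin of $f$ disjoint from $J$. Take a horseshoe for a map $g$ with $J_g\ne\hat{\mathbb C}$. Let $h:D\to\hat{\mathbb C}$ be holomorphic with $h(\ell)\subset\Omega$. Suppose that $X=h^{-1}(J)$ is non-empty and that $\gamma_i^{-1}(X)=X$ for $i=0,1$. Then $h$ is $(g,f)$-algebraic.*

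*Proof.* Since $J_f\subset J$, the basin $\Omega$ is a component of $\hat{\mathbb C}\setminus J$. Let $V$ be the component of $D\setminus X$ containing $\ell$. Then $\gamma_iV\subset V$ and $hV\subset\Omega$. The endpoint of each $\beta_\omega$ lies in $X$.

The map $h$ is injective on some $D_w$. By Lemma 1 we may replace $h$ by $h\gamma_w$, and so assume that $h$ is injective. Put
$$h_w=h\gamma_w,\qquad y_w=h_w(z_*),\qquad e_w=h_w(\ell).$$
The set $e_w$ contains $y_w,y_{w0},y_{w1}$. By Schwarz–Pick for $h_w:V\to\Omega$, its hyperbolic diameter in $\Omega$ is at most a constant $A$.

**Claim.** *There are a compact set $K\subset\Omega$, a constant $C$, and a word $\omega$ that is not eventually periodic, with the following property. For infinitely many $n$, the set $f^m(e_{\omega|n})$ meets $K$ for some $m\le Cn$.*

**Step 1: the claim implies the proposition.** Apply Lemma 3 to the maps $h_{\omega|n}$, with $\mathcal A=\{f\}$ and $D'=\overline{D_0\cup D_1}$. We obtain $f^{m_n}h_{\omega|n}=H$ along a subsequence on which $m_n$ is strictly increasing.

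Let $n_0$ be its first index, and write $\omega=(\omega|n_0)\omega'$. Infinitely many non-empty prefixes $v$ of $\omega'$ satisfy
$$f^{b(v)}H\gamma_v=H\quad\text{for some } b(v)\ge1.$$
Fix one such $v$. If $vv'=v'v$ for all the others $v'$, then $\omega'=v\omega'$, which is excluded. So $vv'\neq v'v$ for some $v'$.

Put $a=N|vv'|$ and $b=b(v)+b(v')$. Then $Hg^a=f^bH$ on $D_{vv'}\cup D_{v'v}$. The map $g^a$ sends this set two-to-one onto $D$ and has a repelling fixed point in it. By (I), $H$ is $(g,f)$-algebraic. By Lemma 1, so is $h$.

**Step 2: the claim for an attracting basin.** Let $K$ be a closed hyperbolic ball about the attracting point, with $y_\emptyset$ in its interior. Some iterate $f^C$ maps the closed hyperbolic $A$-neighbourhood of $K$ into $K$. By induction, $f^{C|w|}(y_w)\in K$ for every $w$.

**Step 3: charts in a parabolic basin.** Now let $\Omega$ be parabolic, with Fatou coordinate $\Phi:\Omega\to\mathbb C$, so that $\Phi f=\Phi+1$. There is a forward invariant petal $P_0$, entered by every orbit in $\Omega$, which $\Phi$ maps conformally onto $\{\operatorname{Re}\zeta>0\}$.

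Let $\mathcal P$ be the union of the forward orbits of the critical values of $f:\Omega\to\Omega$. Put
$$\Pi_R=\{\operatorname{Re}\zeta\le R,\ |\operatorname{Im}\zeta|\le R\},\qquad W^+=\mathbb C\setminus\Pi_R,\qquad W=\mathbb C\setminus\Pi_{R+1}.$$
Choose $R>0$ so large that $\Phi$ maps those critical values, and the finite set $\mathcal P\setminus P_0$, into $\Pi_R$.

The map $\psi=(\Phi|_{P_0})^{-1}$ on $\{\operatorname{Re}\zeta>R\}$ extends to $\psi:W^+\to\Omega$, with $\Phi\psi=\mathrm{id}$ and $f\psi(\zeta)=\psi(\zeta+1)$. To see this, lift $\psi(\zeta+1)$ under $f$ successively on the simply connected domains $W^+\cap\{\operatorname{Re}\zeta>R-j\}$. No critical value is met, because $W^++1\subset W^+$. By the choice of $R$,
$$y\in\mathcal P,\ \ \Phi(y)\in W^+\quad\Longrightarrow\quad y=\psi(\Phi(y)). \tag{3}$$

Define
$$K=\psi\big(\{R+1\le\operatorname{Re}\zeta\le R+2,\ |\operatorname{Im}\zeta|\le R+1\}\big),\qquad \Theta=\Omega\cap\bigcup_{m\ge0}f^{-m}K .$$
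A *chart* is a holomorphic map $\phi:W^+\to\Omega$ with $f^{k+1}\phi=f\psi$ for some $k\ge0$. Then $\Phi\phi(\zeta)=\zeta-k$, so $\phi$ is injective. Every point of $\partial W$ has a positive integer translate in the rectangle defining $K$. Hence
$$\phi(\partial W)\subset\Theta. \tag{4}$$

*Every $y\in\Omega\setminus\Theta$ lies in $\phi(W)$ for some chart $\phi$.* If $y\in\psi(W)$, take $\phi=\psi$. Otherwise let $k+1$ be the first entry time of $y$ into $\psi(W)$, and put $\zeta=\Phi(f^ky)$. Then $f^{k+1}y=\psi(\zeta+1)$ with $\zeta+1\in W$. This point is not in $K$, so $\zeta\in W$. By minimality, $f^ky\neq\psi(\zeta)$.

Lift $f\psi$ under $f$ to a map $\tilde\psi:W^+\to\Omega$ with $\tilde\psi(\zeta)=f^ky$. The two lifts $\tilde\psi$ and $\psi$ differ at every point, and $\Phi\tilde\psi=\mathrm{id}$. By (3), $\tilde\psi$ omits $\mathcal P$. It therefore lifts under $f^k$ to a chart sending $\zeta$ to $y$.

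**Step 4: the claim for a parabolic basin.** Call $w$ *good* if $e_w$ meets $\Theta$. In that case some iterate of $f$ maps $e_w\cup e_{w0}\cup e_{w1}$ into the closed hyperbolic $2A$-neighbourhood of $K$, where $\Phi$ is bounded. So there is $r_1>0$ such that the Euclidean diameter of $\Phi(e_v)$ is at most $r_1$ whenever $v$ is empty, good, or a good word followed by one letter.

Fix a smooth function $\chi$ with compact support in $D$, equal to $0$ on $D_0$ and to $1$ on $D_1$. Let $E$ be its Dirichlet integral, and put $r_2=2r_1e^{2\pi E}$. We prove:

> (∗) If $\operatorname{diam}\Phi(e_v)\le r_1$, then some good word $w$ beginning with $v$ satisfies $|\Phi(y_w)-\Phi(y_v)|\le r_1+r_2$.

We may assume that $v$ is not good. Then $y_v=\phi(\zeta_*)$ for a chart $\phi$ and some $\zeta_*\in W$. Let $Q=W\cap\{|\zeta-\zeta_*|<r_2\}$. The two paths $h_v(\beta_{000\ldots})$ and $h_v(\beta_{111\ldots})$ start at $y_v$ and end in $J$. Since $\phi(\overline Q)$ is compact in $\Omega$, each has a first point on $\phi(\partial Q)$.

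If one of these two points lies on $\phi(\partial W)$, it belongs to $\Theta$ by (4). It also belongs to some $e_w$ with $w$ beginning with $v$, and (∗) follows.

Otherwise both paths, lifted by $\phi$, reach the circle of radius $r_2$ about $\zeta_*$ while staying in $W$. For $r_1<r<r_2$, let $\zeta_0,\zeta_1$ be their first points on the circle $S_r=\{|\zeta-\zeta_*|=r\}$. As $r>r_1$, we have $\phi(\zeta_i)\notin e_v$. Hence $\phi(\zeta_i)\in h_v(D_i)$.

One of the two arcs of $S_r$ between $\zeta_0$ and $\zeta_1$ lies in $W$. Indeed, if both met the convex set $\Pi_{R+1}$, a chord contained in $\Pi_{R+1}$ would separate $\zeta_0$ from $\zeta_1$ in the closed disk. But the lifted paths join them in that disk within $W$.

Extend $\chi h_v^{-1}$ by zero to the sphere, and put $\tau=\chi h_v^{-1}\phi$ on $W$. By conformal invariance, $\tau$ has Dirichlet integral at most $E$. Since $\tau(\zeta_i)=i$, Cauchy–Schwarz gives $\int_{S_r\cap W}|\nabla\tau|^2ds\ge1/(2\pi r)$. Integrating in $r$ yields
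$$E\ge\frac1{2\pi}\log\frac{r_2}{r_1}>E.$$
This contradiction proves (∗).

Apply (∗) to the empty word, and then to $w0$ and $w1$ for each good word $w$ obtained. This produces a full binary tree of good words. Each step increases the length by at least 1 and changes $\Phi(y_w)$ by at most $2r_1+r_2$. So $|\Phi(y_w)|=O(1+|w|)$ on this tree.

For such a word, choose $y\in e_w$ and $m$ with $f^my\in K$. Then $m=\Phi(f^my)-\Phi(y)=O(1+|w|)$. The tree determines uncountably many infinite words, so one of them is not eventually periodic. This proves the claim. ∎

## 6. Proof of Theorem A

Put $J=J_f$. Replace $f$ by an iterate so that its finitely many periodic Fatou components are invariant. The map $g$ sends components of $\hat{\mathbb C}\setminus J$ properly onto such components. So for large $k$, the map $f^kg$ sends each $f$-invariant component onto an $f$-invariant component. Some iterate $u$ of $f^kg$ therefore satisfies
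$$u(\Delta)=f(\Delta)=\Delta$$
for a component $\Delta$.

It suffices to prove $u^*\mu_f\propto\mu_f$. This gives $\mu_{f^kg}=\mu_f$, and hence $g^*\mu_f\propto(f^kg)^*\mu_f\propto\mu_f$. Comparing masses identifies the constant as $\deg g$. Note that $u^{-1}(J)=J$, although we do not yet know that $J_u=J$.

**Case 1: $\Delta$ is a basin of $f$.** By Lemma 4, $f$ has a horseshoe with $\ell\subset\Delta$. Proposition 5 with $h=u|_D$ shows that $u$ is $(f,f)$-algebraic. Apply Lemma 1 with $U=\hat{\mathbb C}$.

**Case 2: $\Delta$ is a Herman ring.** A proper holomorphic self-map of an annulus of finite modulus is an automorphism. So $u^2$ acts as a rotation and commutes with $f$. Commuting maps have the same measure of maximal entropy.

In the remaining cases $\Delta$ is a Siegel disk. Identify it with $\mathbb D$, so that $f$ becomes an irrational rotation $R$ and $u$ becomes a finite Blaschke product $b$. The mean of $|b'|$ on $\mathbb T=\partial\mathbb D$ is $\deg b$.

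**Case 3: $|b'|\ge1$ on $\mathbb T$.** If $\deg b=1$, then $b$ is a rotation, and $u$ commutes with $f$.

Otherwise $|b'|=1$ at only finitely many points of $\mathbb T$. Choose $j$ so that $R^jb$ fixes none of them. By the Denjoy–Wolff theorem, $v=f^ju$ has an attracting fixed point in $\Delta$. Its immediate basin contains $\Delta$ and avoids the closed invariant set $J$, so it equals $\Delta$.

Take a horseshoe for $v$ with $\ell\subset\Delta$. Apply Proposition 5 with both maps equal to $v$, and with $h=f|_D$. By Lemma 1, $f^*\mu_v\propto\mu_v$. Hence $\mu_v=\mu_f$, and $u^*\mu_f\propto v^*\mu_f\propto\mu_f$.

**Case 4: $|b'(\xi)|<1$ for some $\xi\in\mathbb T$.** We show that this is impossible.

*First we find a composition $\gamma$ of copies of $f$ and $u$, and a disk $D$ centred on $\partial\Delta$, with $\gamma(D)\Subset D$.* This is a closing argument of the kind familiar from Pesin theory.

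In the disk coordinate, choose a small round disk $B$ about $\xi$ on which $b$ is injective and $\sup|b'|<1$. If $R^jb(\xi)$ is close enough to $\xi$, then $c=R^jb$ contracts $B$ into itself, with a fixed point $\xi'\in B\cap\mathbb T$. Choose $l\ge1$ with $R^l\xi'\in B$. For large $n$, the maps $c^n$ and $R^lc^n$ send $V=B\cap\mathbb D$ injectively onto disjoint subsets of $V$.

Let $a_0,a_1$ be the corresponding compositions of $f$ and $u$, and regard $V$ as a subset of $\Delta$. Since $f|_\Delta$ is injective, $f$ has another Fatou component. We may thus use a Euclidean coordinate on the sphere in which $\Delta$ is bounded.

Fix $z\in V$. By Lemma 2, for almost every $\omega$ the points $a_{\omega_1}\cdots a_{\omega_n}(z)$ converge to a point $\pi(\omega)$, and their expected distance from it is $O(2^{-n/2})$. In the disk coordinate these points approach $\mathbb T$, so $\pi(\omega)\in\partial\Delta$.

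Take further independent random letters $i_1,i_2,\dots$, and set
$$F_k=a_{i_k}\cdots a_{i_1},\qquad p_k=F_k(\pi(\omega))=\pi(i_k\cdots i_1\omega),$$
$$t_k=|a_{i_{k+1}}'(p_k)|,\qquad \delta_k=|F_k(z)-p_k|>0 .$$
The process $(p_k,t_k)$ is stationary and ergodic, being a factor of a Bernoulli shift. Since $\mathbb E\,\delta_k=O(2^{-k/2})$, almost surely $\delta_k\le2^{-k/4}$ for large $k$. Taylor's formula gives $\delta_{k+1}/\delta_k=t_k+O(\delta_k)$.

If $\mathbb E\log t_0>-\infty$, then $k^{-1}\log t_k\to0$ almost surely, so $\delta_{k+1}/\delta_k=t_k(1+o(1))$. The ergodic theorem then gives $\mathbb E\log t_0=\lim k^{-1}\log\delta_k<0$. Thus $\mathbb E\log t_0<0$ in every case. By monotone convergence, $\mathbb E\log(t_0+\varepsilon)<0$ for some $\varepsilon>0$.

Fix a typical realization. Then $\Lambda_k=\prod_{j<k}(t_j+\varepsilon)\to0$. For small $r>0$, Taylor's formula and induction give
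$$F_k(B(p_0,r))\subset B(p_k,r\Lambda_k)\quad\text{for all }k.$$
By Poincaré recurrence, a subsequence of $p_k$ tends to $p_0$. So $D=B(p_0,r)$ and a suitable $\gamma=F_k$ are as required.

*Now we apply Lemma 3* to $h_n=\gamma^n|_D$, with $D'=\overline{\gamma D}$ and $\mathcal A=\{f,u\}$. Pick $y\in D\cap\Delta$. In the disk coordinate, Schwarz–Pick gives $1-|\gamma^ny|\ge e^{-Cn}$ for $n\geq1$.

The mean of $|b'|$ on $\mathbb T$ is at least 1, so $|b'|>1$ on some arc. As $R$ is irrational, there are $\kappa>1$, $r_0<1$ and $j_0$ with the following property: whenever $r_0<|\zeta|<1$, some $0\le j\le j_0$ satisfies
$$1-|b(R^j\zeta)|\ge\kappa(1-|\zeta|).$$
Hence a composition of $O(n)$ elements of $\mathcal A$ sends $\gamma^ny$ into the compact set $\{|\zeta|\le r_0\}\subset\Delta$.

By Lemma 3, infinitely many of the rational maps $s_n\gamma^n$ coincide. But their degrees tend to infinity. This contradiction excludes Case 4 and proves Theorem A. ∎

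## 7. Proof of Theorem B

By Lemma 1, it suffices to prove that $\sigma$ is algebraic. Shrink $U$ so that $\sigma$ is injective. After inverting $\sigma$ if necessary and passing to iterates, we may assume that $g$ has a basin $\Omega$ and that all periodic Fatou components of $f$ are invariant.

Take a horseshoe and a branch $\eta$ from Lemma 4. Let $V\subset\Omega$ be the component of $D\setminus J_g$ containing $\ell$. For suitable $m$ and $w$, the map $h=f^m\sigma\eta\gamma_w$ is injective on $D$ and sends $V$ into an invariant Fatou component $\Delta$ of $f$.

If $\Delta$ is a basin, Proposition 5 and Lemma 1 finish the proof. We assume that $\Delta$ is a rotation domain and derive a contradiction.

Let $(R_s)_{s\in\mathbb R}$ be the rotation flow of $\Delta$, with $R_1=\mathrm{id}$ and $R_\alpha=f|_\Delta$, where $\alpha$ is irrational. Put
$$\phi^s=h^{-1}R_sh,\qquad \mathcal G=\{k\alpha+l:\ k\ge1,\ l\in\mathbb Z\}.$$
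Choose $z'\in V$ such that $h(z')$ is not fixed by the flow, and such that $z'$ has a neighbourhood $O$ whose images $g^m(O)$, $m\ge0$, are pairwise disjoint. The Koenigs, Böttcher or Fatou coordinate provides such a neighbourhood for every non-preperiodic point of $\Omega$.

Fix a domain $V_0\Subset V$ containing $z_*$ and $z'$. Fix $s_0>0$ such that, for $|s|<s_0$, the map $\phi^s:V_0\to V$ is defined and $\phi^s(z')\in O$. Let $M$ be the number of maps in (F) for $g$ and $D$.

**Claim.** *For every $t\in\mathcal G$ close enough to $0$, there are $m\ge0$ and $0\le i<j\le M$ with $g^m\phi^{it}=g^m\phi^{jt}$ on $V_0$.*

*Proof.* Choose $\delta>0$ such that all the paths $h(\beta_\omega)$ are at distance more than $2\delta$ from the complement of $h(D)$.

For fixed $s$ and $n$, the maps $R_sh\gamma_w|_V$ with $|w|=n$ are injective and have disjoint images. By Lemma 2, the part of $R_sh(\beta_\omega)$ after its first $n$ edges, without the endpoint, has expected diameter at most $C2^{-n/2}$. Here $C$ is independent of $s$. Fix $n$ with $(M+1)C2^{-n/2}<\delta$.

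Let $t=k\alpha+l$ be so small that $M|t|<s_0$, and that each $R_{jt}$, $0\le j\le M$, moves every point of $\bigcup_{|w|\le n}h\gamma_w(\ell)$ by less than $\delta$. For some $\omega$, the tails corresponding to $s=0,t,\dots,Mt$ all have diameter less than $\delta$. Since $R_{jt}=f^{jk}$ on $\Delta$, we get
$$f^{jk}h(\beta_\omega)\subset h(D)\qquad(0\le j\le M),$$
endpoint included.

The maps $\phi_j=h^{-1}f^{jk}h$ are therefore holomorphic on a connected neighbourhood $U'$ of $\beta_\omega$. They satisfy $\phi_j^{-1}(J_g)=U'\cap J_g$ and agree with $\phi^{jt}$ near $z_*$.

For a long prefix $w$ of $\omega$, we have $D_w\subset U'$. The set $\gamma_w(\ell)$ is joined to $z_*$ in $U'\setminus J_g$, so $\phi_j\gamma_w(\ell)\subset\Omega$. Proposition 5, with both maps equal to $g$, and Lemma 1 give $(\phi_j\gamma_w)^*\mu_g=c_j\mu_g$ on $D$.

Lengthening $w$, we may assume that all $c_j\le1$. Choose $m_j\ge0$ with $1\le c_j(\deg g)^{m_j}\le\deg g$. By the definition of $M$, two of the $M+1$ maps $g^{m_j}\phi_j\gamma_w$ coincide. Analytic continuation, first in $U'$ and then in $V_0$, gives $g^{m_i}\phi^{it}=g^{m_j}\phi^{jt}$ on $V_0$. Evaluating at $z'$ and using the choice of $O$ gives $m_i=m_j$. This proves the claim.

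For each $m$, the function $\theta_m(s)=g^m\phi^s(z')$ is real-analytic and non-constant on $(-s_0,s_0)$. The claim, evaluated at $\phi^s(z')$, gives $\theta_m(s+it)=\theta_m(s+jt)$ for $s$ near $0$. So $\theta_m$ extends analytically to $\mathbb R$ with period $(j-i)t$. The same holds for every larger $m$.

The set $\mathcal G$ contains pairs of rationally independent numbers arbitrarily close to $0$. Indeed, as $k\alpha+l\to0$, the ratios $-l/k$ tend to the irrational number $\alpha$, so they take infinitely many values. Applying the claim to such a pair shows that some $\theta_m$ has two rationally independent periods. It is then constant, a contradiction. ∎
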